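\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Regular combinatorial structures of nearly linear size}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $V$ be a $d$-dimensional space of rational-valued functions on a finite set $B$. Kuperberg, Lovett and Peled proved, under divisibility, boundedness and symmetry conditions, that some subset of $B$ of size about $c_2c_3^2d^6$ reproduces the average of every function in $V$. Here $c_2$ and $c_3$ bound integer spanning sets of $V$ and $V^\perp$. Under the same conditions we lower the threshold to $O(c_3d\log^6(2c_2c_3d))$, and we show that this is optimal up to the logarithmic factor. As consequences, there are $t$-wise permutations of size $O(n^{2t}\log^6 n)$, and simple $t$-designs on $v$ points with $O_t(v^t\log^6v)$ blocks for every block size. We also extend the asymptotic count of such subsets down to sizes nearly quadratic in $d$, below which it can fail. The existence proof replaces the local central limit theorem by an absorber, built from the reverse Minkowski theorem and a copying lemma for subset sums.
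\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Let $B$ be a finite set and $V$ a vector space of functions $B\to\Q$, of dimension $d\ge1$. We look for a subset $T\subset B$ of a prescribed size $N$ such that
\begin{equation}\label{eq:design}
\frac1{|T|}\sum_{b\in T}f(b)=\frac1{|B|}\sum_{b\in B}f(b)\qquad\text{for all }f\in V.
\end{equation}
Orthogonal arrays, $t$-designs and $t$-wise permutations are all of this form. If the points of $T$ may carry unequal weights, then $d+1$ points suffice by Carath\'eodory's theorem. The question is how much more it costs to have equal weights and distinct points.

Kuperberg, Lovett and Peled \cite{KLP} showed that the cost is polynomial in wide generality. Suppose that $V$ contains the constants and is invariant under a transitive group. Suppose also that $V$ is spanned by integer vectors of $\ell_\infty$ norm at most $c_2$, and $V^\perp$ by integer vectors of $\ell_1$ norm at most $c_3$. Their main theorem gives a solution for every $N$ that meets a necessary divisibility condition and satisfies
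\begin{equation}\label{eq:old}
\min(N,|B|-N)\ge C\,c_2\,c_3^2\,d^6\log^6(2c_3d).
\end{equation}
Our main theorem, Theorem~\ref{thm:main}, reaches the same conclusion from the same hypotheses when
\begin{equation}\label{eq:new}
\min(N,|B|-N)\ge C\,c_3\,d\,\log^6(2c_2c_3d).
\end{equation}
The product $c_3d$ cannot be reduced by more than a constant factor (Proposition~\ref{prop:sharp}). Our second result, Theorem~\ref{thm:count}, proves the counting formula of \cite{KLP} with $d^2$ in place of $d^6$ and with an error term of the optimal order.

We first describe what follows for the three families studied in \cite{KLP}. Throughout, $C$ denotes a sufficiently large absolute constant and $[n]=\{1,\dots,n\}$.

\subsection{Orthogonal arrays}

A set $T\subset[q]^n$ is an \emph{orthogonal array of strength $t$} if any $t$ coordinates of a uniform element of $T$ are uniformly distributed on $[q]^t$. This forces $q^t$ to divide $|T|$.

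\begin{thm}[Orthogonal arrays]\label{thm:OA}
Let $q\ge2$, $1\le t\le n$ and $d=\sum_{i=0}^t\binom ni(q-1)^i$. If $q^t$ divides $N$ and $\min(N,q^n-N)\ge C2^td\log^6d$, then $[q]^n$ contains an orthogonal array of strength $t$ and size $N$.
\end{thm}

Since $d\le(eqn/t)^t$, there is always an array of size at most $(Cqn/t)^t\log^6(qn)$. The bound in \cite{KLP} is $(Cqn/t)^{Ct}$.

\subsection{Designs}

A \emph{simple $t$-$(v,k,\lambda)$ design} is a family of distinct $k$-subsets of $[v]$, called blocks, which covers every $t$-subset exactly $\lambda$ times. If there are $N$ blocks, then $N\binom ks/\binom vs$ must be an integer for $0\le s\le t$.

\begin{thm}[Designs]\label{thm:designs}
Let $1\le t\le k\le v$. Suppose that $N\binom ks/\binom vs$ is an integer for $0\le s\le t$ and that
\[
\min\Big(N,\binom vk-N\Big)\ge C2^t\binom vt\log^6\Big(2\binom vt\Big).
\]
Then there is a simple $t$-$(v,k,\lambda)$ design with $N$ blocks, where $\lambda=N\binom kt/\binom vt$.
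\end{thm}

The admissible $N$ are the multiples of a number that is at most $4^t\binom vt$ \cite[Section~3.3]{KLP}. So for fixed $t$ and \emph{every} $k$ there is a simple design with $O_t(v^t\log^6v)$ blocks, whereas \eqref{eq:old} requires more than $\binom vt^6$. When $k=v^{o(1)}$ our bound is within a factor $v^{o(1)}$ of the lower bound $\binom vt/\binom kt$.

\subsection{Permutations}

A set $T\subset S_n$ is a \emph{$t$-wise permutation} if a uniform element of $T$ sends each $t$-tuple of distinct points to a uniformly distributed such tuple. Its size must be a multiple of $n!/(n-t)!$.

\begin{thm}[$t$-wise permutations]\label{thm:perms}
Let $n\ge2$ and $1\le t\le n$. If $n!/(n-t)!$ divides $N$ and $\min(N,n!-N)\ge Cn^{2t}\log^6n$, then $S_n$ contains a $t$-wise permutation of size $N$. In particular it always contains one of size $O(n^{2t}\log^6n)$.
\end{thm}

For fixed $t\ge4$ the best earlier bound known to us is $n^{12t+o(1)}$, which comes from \eqref{eq:old}.

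\subsection{Proof overview}

A basis of $V$ gives a map $\phi:B\to\Z^d$, and the task is to write a certain lattice point as a subset sum of the vectors $\phi(b)$. In \cite{KLP} this is done by proving a Gaussian approximation for the probability that a random subset succeeds. That approximation can be wrong by a factor $e^{\Theta(d^2/N)}$, so it cannot reach \eqref{eq:new}. We instead set aside a random set $J$, solve the problem approximately on $B\setminus J$ by discrepancy rounding, and cancel the error with a subset of $J$. Three steps show that $J$ can cancel every small error.

The first step ignores that coefficients must be $0$ or $1$. We find a set $S$ of nearly $d$ points whose lattice of integer relations is so dense that every real solution supported on $S$ is within about $c_3$ of an integer solution, in every coordinate. The set $S$ maximizes a potential defined by determinants of sublattices. The short vectors spanning $V^\perp$ force all quotients of the relation lattice to have small determinant, and the reverse Minkowski theorem turns this into a bound on a theta series.

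The second step transfers the bound from $S$ to a random set $I$ of slightly larger size. It compares $I$ with the translates of $S$ under the symmetry group, by Jensen's inequality.

The third step simulates integer coefficients by coefficients in $\{0,1\}$. We show that the subset sums of an independent random set, only polylogarithmically larger than $I$, contain a translate of \emph{all} the subset sums of $I$. Such a set acts as a fresh copy of $I$. Our absorber $J$ consists of roughly $c_3$ disjoint copies.

\subsection{Related work}

The theorem of \cite{KLP} has been applied to designs over finite fields \cite{FLV}, ordered orthogonal arrays \cite{SW} and designs in polar spaces \cite{Weiss}, and it was extended to large sets of designs in \cite{LRV}. These works keep the sixth power of the dimension. We know of no earlier improvement of \eqref{eq:old} in general.

In special cases more is known. For fixed $k$ and $t$ and large $v$, Keevash \cite{Keevash} and Glock, K\"uhn, Lo and Osthus \cite{GKLO} construct designs even with $\lambda=1$, so Theorem~\ref{thm:designs} is of interest when $k$ or $t$ grows. Linear codes give small orthogonal arrays when $q$ is a prime power. For general $q$, Harvey and Sahami \cite{HS} give explicit arrays, with repeated rows allowed, of size $(Cqn/t)^{35t}$ and of size $(qP)^t$ for any prime $P>n$ with $P\equiv1\pmod q$. For fixed $q$ and $t$ the latter is smaller than our bound by the logarithmic factor. Theorem~\ref{thm:OA} is uniform in all parameters, and gives distinct rows and every admissible size above the threshold. The Fourier method of \cite{KLP} has also been developed for the discrepancy of random matrices and for random integer programs \cite{HR,FS,BDM}.

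Several ideas in our proof come from elsewhere. Rounding a fractional solution and correcting it from a reserve is familiar in the study of subset sums in bounded dimension; see Conlon, Fox and Pham \cite{CFP} and Chen, Hu, Mao and Zhang \cite{CHMZ}. The intersection step in our copying lemma is that of Szemer\'edi's cube lemma \cite{Sz}, and the amplification step uses Shearer's entropy inequality \cite{CGFS}. Our use of submodularity of determinants follows the theory of stable lattices \cite{Stuhler,Grayson}. The theta series method is due to Banaszczyk \cite{Ban93}; see also \cite{MR}. The reverse Minkowski theorem was conjectured by Dadush and proved by Regev and Stephens-Davidowitz \cite{RS}. The framework, the condition on $V^\perp$ and the Fourier set-up for counting are from \cite{KLP}.

\subsection{Paper organization}

Section~\ref{sec:framework} states the general theorems. Section~\ref{sec:applications} derives the three applications and gives the examples that show sharpness. Section~\ref{sec:proof} contains the proofs of the general theorems, and Section~\ref{sec:summary} lists what remains open.

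\section{General framework}\label{sec:framework}

Let $\phi:B\to\Z^d$ be a map whose coordinates form a basis of $V$. For $x\in\R^B$ and $T\subset B$ write $\phi(x)=\sum_bx_b\phi(b)$ and $\phi(T)=\sum_{b\in T}\phi(b)$. Put $\LL=\phi(\Z^B)$, a lattice of rank $d$, and note that $V^\perp=\{\gamma\in\Q^B:\phi(\gamma)=0\}$. The following five conditions, in which $c_1,c_2,c_3$ are positive integers, are those of \cite{KLP}. None depends on the choice of basis.

\paragraph{Divisibility.} $c_1$ is the least positive integer with $\frac{c_1}{|B|}\phi(B)\in\LL$. It divides the size of every solution of \eqref{eq:design}.

\paragraph{Boundedness of $V$.} Integer vectors of $\ell_\infty$ norm at most $c_2$ span $V$. We always take the coordinates of $\phi$ from among these vectors.

\paragraph{Boundedness of $V^\perp$.} Integer vectors of $\ell_1$ norm at most $c_3$ span $V^\perp$.

\paragraph{Symmetry.} The group $G$ of permutations $g$ of $B$ with $f\circ g\in V$ for all $f\in V$ is transitive. For each $g\in G$, the map $\phi\circ g$ is $\phi$ followed by an invertible linear map.

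\paragraph{Constant functions.} The function $1$ lies in $V$.

\begin{thm}[Main Theorem]\label{thm:main}
Assume the five conditions. If $c_1$ divides $N$ and
\[
\min(N,|B|-N)\ge C\,c_3\,d\,\log^6(2c_2c_3d),
\]
then some $T\subset B$ with $|T|=N$ satisfies \eqref{eq:design}.
\end{thm}

The dependence on $c_3$ and $d$ is optimal up to the logarithm, whatever their relative size.

\begin{prop}\label{prop:sharp}
Let $r\ge1$ and $h\ge14$ be integers with $h\equiv2\pmod3$. There are pairs $(B,V)$, with $|B|$ arbitrarily large, which satisfy the five conditions with $d=3r$, $c_1=r$, $c_2=h$ and $c_3=2h+2$, and which have no solution of size $N$ for some multiple $N$ of $c_1$ with $c_3d/20\le N\le|B|/2$.
\end{prop}

For counting, view $\phi$ as a $|B|\times d$ matrix and set $\rho(V)=\det(\LL)/\sqrt{\det(\phi^{\mathsf T}\phi)}$, as in \cite{KLP}.

\begin{thm}\label{thm:count}
Assume the five conditions. Suppose that $c_1$ divides $N$ and that $N_*=\min(N,|B|-N)$ is at least $Cc_3^2d^2\log^4(2c_2c_3d)$. Put $p=N/|B|$. Then the number of solutions of \eqref{eq:design} of size $N$ is
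\[
\frac{\rho(V)}{(2\pi p(1-p))^{d/2}\,p^N(1-p)^{|B|-N}}\Big(1+O\Big(\frac{d^2}{N_*}\Big)\Big),
\]
with an absolute implied constant.
\end{thm}

In \cite{KLP} this formula is proved under \eqref{eq:old}, with relative error $O(d^3\log^{3/2}(2c_2d)/\sqrt{N_*})$. The order $d^2/N_*$ is best possible; see Section~\ref{sec:sharp}.

\section{Applications}\label{sec:applications}

For each of the three families we take the following facts from \cite[Sections~3.2--3.4]{KLP}. The symmetry and constant functions conditions hold, $c_2=1$, and the multiples of $c_1$ are exactly the integers satisfying the divisibility conditions stated in the introduction. We also use the dimensions computed there. It remains to check that one may take $c_3=2^{t+1}$ in each case.

\subsection{Orthogonal arrays}

Here $B=[q]^n$, the space $V$ is spanned by the functions of at most $t$ coordinates, and $d$ is as in Theorem~\ref{thm:OA}. Let $R_i$ be the operator that substitutes $q$ for the $i$th variable of a function. For $U\subset[n]$ let $D_U=\prod_{i\in U}(1-R_i)$. Then
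\[
f=\sum_{U\subset[n]}\Big(\prod_{i\notin U}R_i\Big)D_Uf,
\]
and the term indexed by $U$ depends only on the coordinates in $U$. So $f\in V$ if $D_Uf=0$ for all $|U|=t+1$. The converse holds because $1-R_i$ kills functions that do not depend on coordinate $i$. Each value of such a $D_Uf$ is a signed sum of $2^{t+1}$ values of $f$, which gives $c_3=2^{t+1}$. As $d\ge2^t$, we have $\log(2c_2c_3d)=O(\log d)$, and Theorem~\ref{thm:OA} follows from Theorem~\ref{thm:main}.

\subsection{Designs}

Here $B$ consists of the $k$-subsets of $[v]$, and $V$ is spanned by the functions $b\mapsto1_{a\subset b}$ with $|a|=t$. If $k=t$ or $k\ge v-t$, then $\binom vk\le\binom vt$ and Theorem~\ref{thm:designs} is vacuous. Otherwise $d=\binom vt\ge2^t$. Identify a set $b$ with the monomial $\prod_{i\in b}x_i$. By a theorem of Graver and Jurkat \cite{GJ}, in the form given in \cite{GLL}, the space $V^\perp$ is spanned by the images under $S_v$ of
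\[
(x_1-x_2)(x_3-x_4)\cdots(x_{2t+1}-x_{2t+2})\,x_{2t+3}\cdots x_{k+t+1}.
\]
Hence $c_3=2^{t+1}$, and Theorem~\ref{thm:designs} follows.

\subsection{$t$-wise permutations}

Here $B=S_n$. If $n\le2t+1$ then $n!\le n^{2t}$ and there is nothing to prove, so let $n\ge2t+2$. By \cite[Section~3.4]{KLP}, the space $V$ is spanned by the matrix entries of the irreducible representations $S^\mu$ with $\mu_1\ge n-t$. Moreover $d$ is the number of permutations with an increasing subsequence of length $n-t$. Such a permutation is determined by the other $t$ positions and its values there, so $d\le n^{2t}/t!$.

As a subset of $\Q S_n$, the space $V^\perp$ is the sum of the simple two-sided ideals indexed by the partitions $\mu$ with $\mu_1\le n-t-1$. Consider
\[
\beta=\prod_{j=1}^{t+1}\big(1-(2j-1\;\;2j)\big).
\]
It is non-zero on $S^\mu$ exactly when the restriction of $S^\mu$ to the subgroup $S_2^{t+1}$ contains the sign character. By Young's rule this happens exactly when the conjugate partition $\mu'$ dominates $(2^{t+1},1^{n-2t-2})$. Equivalently $(n-t-1,t+1)$ dominates $\mu$, that is, $\mu_1\le n-t-1$. So $\beta$ generates $V^\perp$ as a two-sided ideal. The elements $g\beta g'$ with $g,g'\in S_n$ therefore span $V^\perp$, and $c_3=2^{t+1}$.

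Finally, $c_3d\log^6(2c_3d)=O(2^tt^6/t!)\cdot n^{2t}\log^6n=O(n^{2t}\log^6n)$. This proves the first assertion of Theorem~\ref{thm:perms}. For the second, take the least admissible $N$ above the threshold, or take $T=S_n$ if $n!-N$ falls below the threshold.

\subsection{Sharpness}\label{sec:sharp}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
Let $X\subset\Z^3$ consist of the six rearrangements of $(0,1,h)$, and let $B=[r]\times X\times[M]$ with $M\ge h$. Let $\phi(j,x,i)\in(\Z^3)^r$ have $x$ in block $j$ and zeros elsewhere. Its coordinates are linearly independent and sum to $h+1$. The group $S_r\times S_3\times S_M$ acts transitively by symmetries. The set $X$ generates the lattice of vectors in $\Z^3$ whose coordinate sum is divisible by $h+1$. Since $3$ divides $h+1$, this gives $c_1=r$.

For each pair of positions, let $x,x'\in X$ be the two triples with entries $0,1$ in these positions, and $y,y'$ the two with entries $0,h$ there. With suitable labels $h(x-x')=y-y'$, which is a relation of $\ell_1$ norm $2h+2$. Each triple has coefficient $\pm h$ in one of these three relations, $\pm1$ in another and $0$ in the third. The relations are therefore independent, and so span all relations on $X$. Together with the relations of norm $2$ between points that differ only in the last coordinate, their copies in the $r$ blocks span $V^\perp$.

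Choose $N_0$ not divisible by $3$ with $h/2-2\le N_0<h/2$, and put $N=rN_0$. Then $c_3d/20\le N\le|B|/2$. A solution of size $N$ has $N_0$ points in block $1$. Say that $n_1$ of their triples begin with $1$ and $n_h$ begin with $h$. Then $n_1+hn_h=N_0(h+1)/3$, that is,
\[
3n_1-N_0=h(N_0-3n_h).
\]
The right side is a non-zero multiple of $h$, while the left side has absolute value at most $2N_0<h$. This is a contradiction.
\end{proof}

For Theorem~\ref{thm:count}, take $B=[d]\times[2k]$, let $V$ consist of the functions of the first coordinate, and let $N=dk$. Then $c_2=1$ and $c_3=2$. There are $\binom{2k}k^d$ solutions, and the main term of the theorem is $(4^k/\sqrt{\pi k})^d$. By Stirling's formula their ratio is $e^{-\Theta(d/k)}=e^{-\Theta(d^2/N)}$.

\section{Proof of main theorems}\label{sec:proof}

\subsection{Subset sum theorem statement}

We prove a statement in which the target need not be a multiple of the average.

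\begin{thm}[Subset sums]\label{thm:sums}
Assume the two boundedness conditions and the symmetry condition. Let $x\in[\delta,1-\delta]^B$, where $\delta|B|\ge Cc_3d\log^6(2c_2c_3d)$. If $\phi(x)\in\LL$, then $\phi(x)=\phi(T)$ for some $T\subset B$.
\end{thm}

Theorem~\ref{thm:main} is the case $x\equiv N/|B|$. Divisibility gives $\phi(x)\in\LL$, and $1\in V$ gives $|T|=N$.

\subsection{Notation and auxiliary lemmas}

Let $C_0$ be a large absolute constant and put
\[
L=\lceil C_0\log(2c_2c_3d)\rceil,\qquad \sigma=c_3L,\qquad m=dL^2,\qquad p_0=m/|B|.
\]
We write $o(1)$ for a quantity that tends to $0$ as $C_0\to\infty$, \emph{uniformly in all other data}. For example, $\log(c_2c_3dL)=o(L)$. The constant $C$ is chosen after $C_0$, so in Theorems~\ref{thm:count} and~\ref{thm:sums} we may assume $|B|\ge4dL^4$, that is, $4L^2p_0\le1$.

Let $V_\R$ be the real span of $V$ and let $V_\Z=V\cap\Z^B$. The map $\theta\mapsto\theta\cdot\phi$ identifies $\R^d$ with $V_\R$, and the dual lattice of $\LL$ with $V_\Z$. We write $\Ex_b$ and $\Ex_g$ for uniform averages over $B$ and $G$. On $V_\R$ we use the inner product $\ip{f,h}=\Ex_bf(b)h(b)$ and its norm $\|f\|$. A \emph{$p$-random} subset contains each point independently with probability $p$.

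A \emph{list} $I$ of points of $B$ may have repetitions. The space $\R^I$ has one coordinate for each entry and carries the Euclidean norm $|\cdot|_I$, written $|\cdot|$ when the list is clear. Functions on $B$ are regarded as vectors in $\R^I$ by restriction, and $\phi(z)$ is defined for $z\in\R^I$ by linearity. We call $I$ \emph{spanning} if restriction is injective on $V_\R$. For a spanning list and $s>0$ define
\[
\Lambda_I=\{z\in\Z^I:\phi(z)=0\},\qquad
\Theta_s(I)=\sum_{n\in\Z^I/V_\Z}\exp\Big(-\pi s^2\min_{f\in V_\R}|n-f|_I^2\Big).
\]
The class of $0$ contributes $1$ to $\Theta_s(I)$. Raising the other terms to a power gives
\begin{equation}\label{eq:power}
\Theta_{s'}(I)-1\le(\Theta_s(I)-1)^{(s'/s)^2}\qquad(s'\ge s).
\end{equation}

Finally, for $S\subset B$ let $\Sigma(S)=\{\phi(T):T\subset S\}$. For $X,Y\subset\Z^d$ write $X\preceq Y$ if $Y$ contains a translate of $X$. This relation is transitive and is preserved by Minkowski sums. Also $\Sigma(S\cup S')\subset\Sigma(S)+\Sigma(S')$, with equality if $S$ and $S'$ are disjoint.

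We need five lemmas. The first two are of a standard kind.

\begin{lemma}[Sampling]\label{lem:sample}
Let $I$ be a $p$-random subset of $B$, where $\mu=p|B|\ge dL$. With probability $1-o(1)$ we have $|I|\le\frac32\mu$ and, for all $f\in V_\R$,
\begin{align}
\tfrac12\mu\|f\|^2\le|f|_I^2&\le\tfrac32\mu\|f\|^2,\label{eq:l2}\\
\sum_{b\in I}|f(b)|&\le2\mu\,\Ex_b|f(b)|.\label{eq:l1}
\end{align}
\end{lemma}

\begin{lemma}[Integer solutions near real ones]\label{lem:cover}
Let $I$ be a spanning list with $\Theta_s(I)\le\frac32$. For every $u\in\R^I$ with $\phi(u)\in\LL$ there is $z\in\Z^I$ with $\phi(z)=\phi(u)$ and $\|z-u\|_\infty\le s\sqrt{\log(6|I|)}$.
\end{lemma}

The other three are the three steps of the proof overview.

\begin{lemma}[An extremal set]\label{lem:extremal}
There is $S\subset B$ such that $|S|\le2dL$, $|f|_S^2\ge\frac12dL\|f\|^2$ for all $f\in V_\R$, and $\Theta_\sigma(S)=1+o(1)$.
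\end{lemma}

\begin{lemma}[Random lists]\label{lem:random}
Let $I$ be the concatenation of two independent $p_0$-random sets $I_0,I_1$. With probability $1-o(1)$, the list $I$ is spanning and $\Theta_{2\sigma}(I)\le\frac32$.
\end{lemma}

\begin{lemma}[Copying]\label{lem:copy}
Let $I$ be a $p_0$-random set and $J$ an independent $4L^2p_0$-random set. Then $\Sigma(I)\preceq\Sigma(J)$ with probability $1-o(1)$.
\end{lemma}

We prove the lemmas in Sections~\ref{sec:sample}--\ref{sec:copy} and deduce Theorem~\ref{thm:sums} in Section~\ref{sec:assemble}. The condition on $V^\perp$ enters only through Lemma~\ref{lem:extremal}.

\subsection{Sampling}\label{sec:sample}

Define $k_b\in V_\R$ by $\ip{f,k_b}=f(b)$ for all $f\in V_\R$. Then $\Ex_b\,k_b\otimes k_b$ is the identity of $V_\R$, so $\Ex_b\|k_b\|^2=d$. By symmetry all the $k_b$ have the same norm. Hence
\begin{equation}\label{eq:kernel}
\|k_b\|^2=d,\qquad|k_b(b')|\le d,\qquad|f(b)|\le\sqrt d\,\|f\|,\qquad|f(b)|\le d\,\Ex_{b'}|f(b')|.
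\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:sample}]
The operator $\sum_{b\in I}k_b\otimes k_b$ is a sum of independent positive semidefinite terms of norm at most $d$, and its mean is $\mu$ times the identity. By the matrix Chernoff bound \cite[Theorem~1.1]{Tropp}, its eigenvalues lie in $[\frac12\mu,\frac32\mu]$ except with probability at most $2de^{-\mu/(12d)}=o(1)$. This is \eqref{eq:l2}. The trace is $d|I|$, which gives $|I|\le\frac32\mu$.

The bound \eqref{eq:l1} is of the type proved by Talagrand \cite{Tal}; here is a short proof. Let $H=\sum_{b\in I}\eps_bk_b$, with independent uniform signs $\eps_b$. Take suprema over $f\in V_\R$ with $\Ex_b|f(b)|=1$. Symmetrization and contraction \cite[Lemma~6.3 and Theorem~4.12]{LT} give
\[
\Ex\sup_f\Big|\sum_{b\in I}|f(b)|-\mu\Big|\le4\,\Ex\sup_f|\ip{f,H}|.
\]
For such $f$ the function $|f|$ is a probability density bounded by $d$. So for $\lambda>0$, Jensen's inequality gives $e^{\lambda|\ip{f,H}|}\le d\,\Ex_be^{\lambda|H(b)|}$. If $\lambda\le1/d$, then by \eqref{eq:kernel}
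\[
\Ex\,e^{\pm\lambda H(b)}=\prod_{b'}\big(1+p(\cosh(\lambda k_{b}(b'))-1)\big)\le e^{\lambda^2\mu d}.
\]
Therefore $\Ex\sup_f|\ip{f,H}|\le\lambda^{-1}\log(2d)+\lambda\mu d$. The choice $\lambda=\sqrt{\log(2d)/(\mu d)}\le1/d$ makes this $2\sqrt{\mu d\log(2d)}=o(\mu)$. Markov's inequality gives \eqref{eq:l1}.
\end{proof}

\subsection{Lattices of relations}

For a lattice $\Gamma$ in a Euclidean space, $\R\Gamma$ is its span, $\Gamma^*\subset\R\Gamma$ is its dual, and $\det\Gamma$ is its covolume in $\R\Gamma$, with $\det\{0\}=1$. Poisson summation gives, for $y\in\R\Gamma$,
\begin{equation}\label{eq:poisson}
\sum_{z\in\Gamma}e^{-\pi|z+y|^2/s^2}=\frac{s^{\rk\Gamma}}{\det\Gamma}\sum_{w\in\Gamma^*}e^{-\pi s^2|w|^2}\cos(2\pi w\cdot y).
\end{equation}
In particular the left side is largest at $y=0$.

Let $I$ be spanning. Then $\R\Lambda_I$ is the orthogonal complement of $V_\R$ in $\R^I$, and orthogonal projection maps $\Z^I$ onto $\Lambda_I^*$. The kernel consists of the $f\in V_\R$ that are integral on $I$. This is the dual lattice of $\phi(\Z^I)$, so it contains $V_\Z$ with index $[\LL:\phi(\Z^I)]$. Thus
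\begin{equation}\label{eq:index}
\Theta_s(I)=[\LL:\phi(\Z^I)]\sum_{w\in\Lambda_I^*}e^{-\pi s^2|w|^2}.
\end{equation}
By the remark after \eqref{eq:poisson}, applied to $\Lambda_I^*$, we also have for every $y\in\R^I$
\begin{equation}\label{eq:shift}
\sum_{n\in\Z^I/V_\Z}\exp\Big(-\pi s^2\min_{f\in V_\R}|n+y-f|_I^2\Big)\le\Theta_s(I).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
By \eqref{eq:index} we have $\phi(\Z^I)=\LL$. Choose $z_0\in\Z^I$ with $\phi(z_0)=\phi(u)$ and put $y=z_0-u\in\R\Lambda_I$. Let $\Phi$ denote the left side of \eqref{eq:poisson} for $\Gamma=\Lambda_I$, as a function on $\R\Lambda_I$. Since $\Theta_s(I)\le\frac32$, any two values of $\Phi$ differ by a factor of at most $3$.

Pick $Y\in\Lambda_I+y$ with probability proportional to $e^{-\pi|Y|^2/s^2}$. For $a\in\R\Lambda_I$, completing the square gives
\[
\Ex\,e^{2\pi Y\cdot a/s^2}=e^{\pi|a|^2/s^2}\,\Phi(y-a)/\Phi(y)\le3e^{\pi|a|^2/s^2}.
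\]
Take $a$ to be the projection to $\R\Lambda_I$ of $\pm r$ times the $i$th unit vector. Markov's inequality gives $\Pr[\pm Y_i>r]\le3e^{-\pi r^2/s^2}$. For $r=s\sqrt{\log(6|I|)}$ these $2|I|$ probabilities sum to less than $1$. So $z=u+Y$ works for some outcome.
\end{proof}

\subsection{An extremal set}

We use the following theorem of Regev and Stephens-Davidowitz.

\begin{fact}[Reverse Minkowski theorem {\cite[Theorem~1.2]{RS}}]\label{fact:RM}
Let $\Gamma$ be a lattice of rank $n\ge1$ all of whose sublattices have determinant at least $1$. Then $\sum_{w\in\Gamma}e^{-\pi\kappa^2|w|^2}\le\frac32$ for $\kappa=10(\log n+2)$.
\end{fact}

By Lemma~\ref{lem:sample} with $\mu=dL$, there is a set $S_0$ with $|S_0|\le\frac32dL$ and $|f|_{S_0}^2\ge\frac12dL\|f\|^2$ on $V_\R$. Put $s=2c_3$. For $S_0\subset S\subset B$ define
\[
\Psi(S)=\min_{\Gamma\subset\Lambda_S}s^{|S|-\rk\Gamma}\det\Gamma,
\]
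where $\Gamma$ ranges over sublattices of all ranks. Since $(\det\Gamma)^2$ is a positive integer, the minimum is attained and $\Psi(S)\ge1$. From now on, let $S\supset S_0$ be a set that \emph{maximizes} $2^{-|S|/2}\Psi(S)$. We write $e_b$ for the unit vector at $b$.

\begin{claim}\label{cl:size}
$|S|\le2dL$.
\end{claim}

\begin{proof}
The integer lattices of two orthogonally complementary rational subspaces of $\R^S$ have the same determinant. The complement of $\R\Lambda_S$ is spanned by the $d$ coordinates of $\phi$, so Hadamard's inequality gives $\det\Lambda_S\le(c_2\sqrt{|S|})^d$. Comparing $S$ with $S_0$, and then taking $\Gamma=\Lambda_S$, we get
\[
2^{|S\setminus S_0|/2}\le\Psi(S)\le\big(2c_2c_3\sqrt{|S|}\big)^d.
\]
If $|S|=xd$ with $x>2L$, then $|S\setminus S_0|\ge xd/4$. Hence $x/8\le\log_2(2c_2c_3\sqrt{xd})=o(x)$, which is impossible.
\end{proof}

\begin{claim}\label{cl:lift}
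For each $b\notin S$ there are a sublattice $\Gamma_b\subset\Lambda_S$ and a vector $z_b\in\Z^S$ such that
\[
\phi(z_b)=\phi(b),\qquad\dist(z_b,\R\Gamma_b)\le1,\qquad s^{|S|-\rk\Gamma_b}\det\Gamma_b\le\sqrt2\,\Psi(S).
\]
\end{claim}

\begin{proof}
By maximality, $\Psi(S\cup\{b\})\le\sqrt2\,\Psi(S)$. Let $\Gamma$ attain $\Psi(S\cup\{b\})$ and put $\Gamma_b=\Gamma\cap\Z^S$. If $\Gamma=\Gamma_b$ then $\Psi(S\cup\{b\})\ge s\Psi(S)$, which is impossible as $s\ge2$. So $\Gamma=\Gamma_b\oplus\Z(ae_b-z_b)$ for some integer $a\ge1$ and some $z_b\in\Z^S$. Then
\[
\sqrt2\,\Psi(S)\ge\Psi(S\cup\{b\})=\big(s^{|S|-\rk\Gamma_b}\det\Gamma_b\big)\sqrt{a^2+\dist(z_b,\R\Gamma_b)^2}.
\]
The first factor on the right is at least $\Psi(S)$ and the second is at least $1$. This forces $a=1$ and gives both inequalities. Finally $\phi(z_b)=\phi(b)$ because $e_b-z_b\in\Gamma$.
\end{proof}

Put $z_b=e_b$ for $b\in S$. Claim~\ref{cl:lift} shows in particular that $\phi(\Z^S)=\LL$.

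\begin{claim}\label{cl:stable}
$\det\Lambda_S\le(2s)^{\rk\Lambda_S-\rk\Gamma}\det\Gamma$ for every sublattice $\Gamma\subset\Lambda_S$.
\end{claim}

\begin{proof}
Let $\Delta\subset\Lambda_S$ minimize $(2s)^{-\rk\Delta}\det\Delta$. We must show that $\Delta=\Lambda_S$. Minimality gives $\Delta=\Lambda_S\cap\R\Delta$. Comparing $\Delta$ with $\Delta+\Z\gamma$ then gives
\begin{equation}\label{eq:gap}
\dist(\gamma,\R\Delta)\ge2s\qquad\text{for all }\gamma\in\Lambda_S\setminus\Delta.
\end{equation}

We next show that $\Gamma_b\subset\Delta$ for each $b\notin S$. The group $\Gamma_b/(\Gamma_b\cap\Delta)\cong(\Gamma_b+\Delta)/\Delta$ is free, of rank $j$ say. We have
\[
(2s)^j\le\frac{\det(\Gamma_b+\Delta)}{\det\Delta}\le\frac{\det\Gamma_b}{\det(\Gamma_b\cap\Delta)}\le\sqrt2\,s^j.
\]
The first inequality is the minimality of $\Delta$. For the second, lift a basis of the quotient to $\Gamma_b$. The two ratios are the volumes of the projections of the resulting parallelepiped orthogonally to $\Delta$ and to $\Gamma_b\cap\Delta$, and the former projection factors through the latter. The third follows from Claim~\ref{cl:lift}, because $\Gamma_b\cap\Delta$ competes in the definition of $\Psi(S)$. Thus $2^j\le\sqrt2$, so $j=0$ and $\Gamma_b\subset\Delta$.

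Consequently $\dist(z_b,\R\Delta)\le1$ for every $b\in B$. Define a linear map $Z:\R^B\to\R^S$ by $Ze_b=z_b$. Let $\gamma\in V^\perp$ be an integer vector with $\|\gamma\|_1\le c_3$. Then $Z\gamma\in\Lambda_S$ and $\dist(Z\gamma,\R\Delta)\le c_3<2s$, so $Z\gamma\in\Delta$ by \eqref{eq:gap}. These vectors span $V^\perp$, hence $Z(V^\perp)\subset\R\Delta$. But $\Lambda_S\subset V^\perp$ and $Z$ fixes $\Lambda_S$ pointwise. Therefore $\Lambda_S\subset\R\Delta$, and $\Delta=\Lambda_S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:extremal}]
Only the bound on $\Theta_\sigma(S)$ remains, and it is trivial if $\Lambda_S=\{0\}$. Let $M\subset\Lambda_S^*$ be a sublattice of rank $j$, and let $\Gamma=\Lambda_S\cap M^\perp$. The lattice $\Lambda_S^*\cap\R M$ is dual to the projection of $\Lambda_S$ to $\R M$. So by Claim~\ref{cl:stable},
\[
\det M\ge\det(\Lambda_S^*\cap\R M)=\det\Gamma/\det\Lambda_S\ge(4c_3)^{-j}.
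\]
Fact~\ref{fact:RM} therefore applies to $4c_3\Lambda_S^*$. Put $\kappa=10(\log|S|+2)=o(L)$. Since $\phi(\Z^S)=\LL$, equation \eqref{eq:index} gives $\Theta_{4c_3\kappa}(S)\le\frac32$. By \eqref{eq:power}, $\Theta_\sigma(S)-1\le2^{-L^2/(16\kappa^2)}=o(1)$.
\end{proof}

\subsection{From the extremal set to a random list}

We prove Lemma~\ref{lem:random}. Let $\vartheta_s(x)=\sum_{j\in\Z}e^{-\pi s^2(x-j)^2}$. By \eqref{eq:poisson} we have $\vartheta_s(x)\le\vartheta_s(0)$. Since $\vartheta_s(0)\le1+3e^{-\pi s^2}$ for $s\ge1$,
\begin{equation}\label{eq:theta0}
\vartheta_s(0)^{3m/2}=1+o(1)\qquad\text{whenever }s^2\ge L/3.
\end{equation}
Write $\bar\vartheta=\vartheta_\sigma/\vartheta_\sigma(0)$, a function with values in $[0,1]$.

Fix an outcome of $I_0$ with $|I_0|\le\frac32m$ that satisfies \eqref{eq:l2} with $\mu=m$. In particular $I_0$ is spanning. For $n\in\Z^{I_0}$ let $f_n\in V_\R$ minimize $|n-f_n|_{I_0}$, and put $w_n=\exp(-\pi\sigma^2|n-f_n|_{I_0}^2)$. Adding an element of $V_\Z$ to $n$ adds the same element to $f_n$. So the following function of $I_1$ is well defined:
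\[
U=\sum_{n\in\Z^{I_0}/V_\Z}w_n\prod_{b\in I_1}\bar\vartheta(f_n(b)).
\]
The term $n=0$ shows that $U\ge1$. We first bound the analogous sum for a translate of the set $S$ of Lemma~\ref{lem:extremal}.

\begin{claim}\label{cl:translate}
Uniformly in $g\in G$ and $y\in\R^{gS}$,
\[
\sum_{n\in\Z^{I_0}/V_\Z}w_n\prod_{b\in gS}\vartheta_\sigma(f_n(b)-y_b)\le1+o(1).
\]
\end{claim}

\begin{proof}
The set $gS$ has all the properties listed in Lemma~\ref{lem:extremal}, so we may take $g$ to be the identity. Expanding the product, the left side becomes the sum of
\[
\exp\big(-\pi\sigma^2(|n-f_n|_{I_0}^2+|n'+y-f_n|_S^2)\big)
\]
over pairs $(n,n')\in\Z^{I_0}\times\Z^S$, modulo simultaneous translation by $V_\Z$. As $S$ is spanning, we may instead let $n'$ run over representatives of $\Z^S/V_\Z$ and let $n$ run over all of $\Z^{I_0}$.

Given $n'$, let $h\in V_\R$ minimize $|n'+y-h|_S$. On $V_\R$ we have $|\cdot|_S^2\ge\frac1{3L}|\cdot|_{I_0}^2$. Two applications of Pythagoras' theorem give
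\begin{align*}
|n-f_n|_{I_0}^2+|n'+y-f_n|_S^2&=|n-f_n|_{I_0}^2+|f_n-h|_S^2+|n'+y-h|_S^2\\
&\ge\tfrac1{3L}|n-h|_{I_0}^2+|n'+y-h|_S^2.
\end{align*}
Sum first over $n$, and then over $n'$ using \eqref{eq:shift}. The result is at most $\vartheta_{\sigma/\sqrt{3L}}(0)^{|I_0|}\,\Theta_\sigma(S)$, which is $1+o(1)$ by \eqref{eq:theta0} and Lemma~\ref{lem:extremal}.
\end{proof}

\begin{claim}\label{cl:mean}
$\Ex\,U\le1+o(1)$, where the expectation is over $I_1$.
\end{claim}

\begin{proof}
Put $A=m/|S|\ge L/2$. For every $f\in V_\R$,
\begin{align*}
\Ex\prod_{b\in I_1}\bar\vartheta(f(b))&\le\exp\big(-m\,\Ex_b[1-\bar\vartheta(f(b))]\big)
=\exp\Big(-A\,\Ex_g\sum_{b\in gS}[1-\bar\vartheta(f(b))]\Big)\\
&\le\Ex_g\prod_{b\in gS}e^{-A(1-\bar\vartheta(f(b)))}
\le\Ex_g\prod_{b\in gS}\big(\vartheta_\sigma(f(b))+e^{-A}\big).
\end{align*}
The four steps use independence, transitivity, Jensen's inequality, and the convexity bound $e^{-A(1-u)}\le u+e^{-A}$ for $u\in[0,1]$.

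Let $\nu$ be the unit point mass at $0$ plus $\sigma e^{-A}$ times Lebesgue measure on $[0,1]$. Since $\int_0^1\vartheta_\sigma=1/\sigma$, we have $\vartheta_\sigma(x)+e^{-A}=\int\vartheta_\sigma(x-y)\,d\nu(y)$. Substitute this in each factor above, take $f=f_n$, and sum with weights $w_n$. Claim~\ref{cl:translate} gives
\[
\Ex\,U\le(1+o(1))(1+\sigma e^{-A})^{|S|}=1+o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:random}]
With probability $1-o(1)$, both $I_0$ and $I_1$ satisfy the conclusions of Lemma~\ref{lem:sample}, and $U\le\frac54$. The last assertion is Markov's inequality for $U-1\ge0$. On this event $|h|_{I_1}^2\le3|h|_{I_0}^2$ for all $h\in V_\R$. Let $(n,n')\in\Z^{I_0}\times\Z^{I_1}$ and $f=f_n+h$. Using $\frac13|a|^2+|a'|^2\ge\frac14|a+a'|^2$, we get
\[
|(n,n')-f|_I^2=|n-f_n|_{I_0}^2+|h|_{I_0}^2+|n'-f_n-h|_{I_1}^2\ge|n-f_n|_{I_0}^2+\tfrac14|n'-f_n|_{I_1}^2.
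\]
Summing over $n\in\Z^{I_0}/V_\Z$ and $n'\in\Z^{I_1}$, and using \eqref{eq:theta0}, gives
\[
\Theta_{2\sigma}(I)\le\sum_nw_n\prod_{b\in I_1}\vartheta_\sigma(f_n(b))=\vartheta_\sigma(0)^{|I_1|}\,U\le\tfrac32.\qedhere
\]
\end{proof}

\subsection{Copying a random set}\label{sec:copy}

We first copy most of a random set, and then use symmetry to copy all of it.

\begin{claim}\label{cl:most}
Let $S\subset B$ be any set and let $I$ be a $\frac14$-random subset of $S$. Let $I'$ be a largest subset of $I$ with $\Sigma(I')\preceq\Sigma(S\setminus I)$. Then $\Ex|I\setminus I'|\le2d\log_2(c_2|S|+1)$.
\end{claim}

\begin{proof}
Go through $S$ in a fixed order, revealing whether each point lies in $I$. We maintain a set $P\subset I$ and a non-empty set $A\subset\Z^d$ such that
\[
A+\Sigma(P)\subset\Sigma(\text{points of $S\setminus I$ seen so far}).
\]
Initially $P=\emptyset$ and $A=\{0\}$. Before revealing the status of the next point $b$, compute
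\[
\eps_b=1-|A\cap(A+\phi(b))|/|A|.
\]
\begin{itemize}
\item If $b\notin I$, replace $A$ by $A\cup(A+\phi(b))$. This multiplies $|A|$ by $1+\eps_b$.
\item If $b\in I$ and $\eps_b\le\frac12$, add $b$ to $P$ and replace $A$ by $A\cap(A-\phi(b))$. This multiplies $|A|$ by $1-\eps_b$.
\item If $b\in I$ and $\eps_b>\frac12$, skip $b$.
\end{itemize}
Each step preserves the inclusion. We have $\log_2(1+\eps)\ge\eps$ on $[0,1]$ and $\log_2(1-\eps)\ge-2\eps$ on $[0,\frac12]$. So, given the past, the expected increase of $\log_2|A|$ is at least $\frac34\eps_b-\frac14\cdot2\eps_b=\frac14\eps_b$. Given the past, the probability of a skip is at most $\frac12\eps_b$.

Hence the expected number of skips is at most twice the expected final value of $\log_2|A|$. At the end $A\subset\Sigma(S)$, so $|A|\le(c_2|S|+1)^d$. The claim follows since $|I'|\ge|P|$.
\end{proof}

We use a form of Shearer's inequality. Let $P$ be a product of finitely many distributions on finite sets, let $P'$ be any distribution on the same space, and let $Y$ be an $\alpha$-random set of coordinates. Then the relative entropies of the marginals satisfy
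\begin{equation}\label{eq:shearer}
\Ex_Y\,D(P'_Y\,\|\,P_Y)\le\alpha\,D(P'\,\|\,P).
\end{equation}
To see this, expand both relative entropies by the chain rule in a fixed order. Since $P$ is a product, convexity shows that the term of a coordinate can only increase when we condition on all earlier coordinates rather than only on those in $Y$.

\begin{proof}[Proof of Lemma~\ref{lem:copy}]
Give the points $b\in B$ independent labels $\omega_b$. The label is $0$ with probability $p_0$, is $j$ with probability $3p_0$ for each $j\in[L^2]$, and is blank otherwise. Let $I=\{b:\omega_b=0\}$. Independently choose independent $\frac1L$-random sets $Y_1,\dots,Y_{L^2}$, and put
\[
I_j=I\cap Y_j,\qquad J_j=\{b\in Y_j:\omega_b=j\}.
\]
The sets $J_j$ are pairwise disjoint. Using fresh randomness, choose $I_j'$ uniformly among the largest subsets of $I_j$ with $\Sigma(I_j')\preceq\Sigma(J_j)$.

The set $I_j\cup J_j$ has expected size $4dL$, and given this set, $I_j$ is a $\frac14$-random subset of it. Claim~\ref{cl:most} and concavity give
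\[
\Ex|I_j\setminus I_j'|\le2d\log_2(4c_2dL+1)=o(dL),\qquad\text{while}\qquad\Ex|I_j|=dL.
\]
Symmetries act on the vectors $\phi(b)$ by invertible linear maps, so the law of $(I_j,I_j')$ is $G$-invariant. By transitivity,
\begin{equation}\label{eq:served}
\Pr[b\in I_j'\mid b\in I_j]\ge\tfrac34\qquad\text{for every }b\in B.
\end{equation}

Fix $b$, and condition on $\omega_b=0$ throughout this paragraph. Let $\EE_j$ be the event that $b\notin I_1'\cup\dots\cup I_j'$, and suppose that $\Pr[\EE_{j-1}]\ge e^{-L/8}$. Let $P$ be the law of the labels on $B\setminus\{b\}$ and let $P'$ be their law given $\EE_{j-1}$. Then $D(P'\|P)\le L/8$. The set $Y_j$ is independent of the labels and $\EE_{j-1}$ jointly. Condition also on $b\in Y_j$. By \eqref{eq:shearer}, the law of $(Y_j,\omega|_{Y_j})$ given $\EE_{j-1}$ has relative entropy at most $\frac18$ with respect to its law without that conditioning. By Pinsker's inequality these two laws are at total variation distance at most $\frac14$. Now $I_j'$ depends only on $(Y_j,\omega|_{Y_j})$ and fresh randomness, so \eqref{eq:served} gives $\Pr[b\in I_j'\mid\EE_{j-1},\,b\in Y_j]\ge\frac12$. Therefore
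\[
\Pr[\EE_j]\le\Big(1-\frac1{2L}\Big)\Pr[\EE_{j-1}]\qquad\text{whenever }\Pr[\EE_{j-1}]\ge e^{-L/8}.
\]
The events $\EE_j$ decrease and $(1-\frac1{2L})^{L^2}\le e^{-L/2}$. It follows that $\Pr[\EE_{L^2}]\le e^{-L/8}$.

Summing over $b$, the expected size of $I\setminus\bigcup_jI_j'$ is at most $me^{-L/8}=o(1)$. So with probability $1-o(1)$,
\[
\Sigma(I)\subset\sum_j\Sigma(I_j')\preceq\sum_j\Sigma(J_j)=\Sigma\Big(\bigcup_jJ_j\Big).
\]
Given $I$, the points with labels in $[L^2]$ form a random subset of $B\setminus I$ with density $3L^2p_0/(1-p_0)\le4L^2p_0$. By adding further random points we can enlarge it to a $4L^2p_0$-random subset $J$ of $B$ that is independent of $I$. As $J\supset\bigcup_jJ_j$, the lemma follows.
\end{proof}

\subsection{Proof of subset sum theorem from auxiliary lemmas}\label{sec:assemble}

We need Banaszczyk's vector balancing theorem \cite{Ban98}, in the rounding form given by the reduction of Lov\'asz, Spencer and Vesztergombi \cite{LSV}.

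\begin{fact}\label{fact:round}
Let $a_1,\dots,a_r\in\R^n$ have Euclidean norm at most $1$, and let $x\in[0,1]^r$. Then there is $x'\in\{0,1\}^r$ with $\|\sum_i(x_i-x_i')a_i\|_\infty=O(\sqrt{\log(2n)})$, with an absolute implied constant.
\end{fact}

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
We may assume $\delta|B|\ge64c_3dL^6$. Put $K=c_3L^2$.

\emph{The absorber.} Let $I_0,I_1,I$ be as in Lemma~\ref{lem:random}. Independently, color the points of $B$ at random so as to obtain $8K$ disjoint sets $J_{i,j}$, for $i\in\{0,1\}$ and $j\in[4K]$, each of which is $4L^2p_0$-random. Their union $J$ is a $32KL^2p_0$-random set, of expected size $32c_3dL^6$. The following hold together with probability $1-o(1)$.
\begin{enumerate}
\item[(a)] $|I|\le3m$, $\Theta_{2\sigma}(I)\le\frac32$, and $|f|_I^2\ge m\|f\|^2$ for all $f\in V_\R$. This is by Lemmas~\ref{lem:sample} and~\ref{lem:random}.
\item[(b)] $\sum_{b\in J}|f(b)|\le\delta\sum_{b\in B}|f(b)|$ for all $f\in V_\R$. This is by \eqref{eq:l1}.
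\item[(c)] For each $i$, at least $2K$ values of $j$ satisfy $\Sigma(I_i)\preceq\Sigma(J_{i,j})$. This is by Lemma~\ref{lem:copy} and Markov's inequality.
\end{enumerate}
Fix such an outcome. Since the $J_{i,j}$ are disjoint, (c) shows that $\Sigma(J)$ contains a translate of $\phi(\{0,\dots,2K\}^I)$. So there is a vector $y$ with
\begin{equation}\label{eq:absorb}
y+\phi(z)\in\Sigma(J)\qquad\text{for all }z\in\Z^I\text{ with }\|z\|_\infty\le K.
\end{equation}
In particular $y=\phi(J')$ for some $J'\subset J$.

\emph{A fractional solution outside $J$.} Write $f^+=\max(f,0)$. For every $f\in V_\R$, the hypothesis on $x$ and (b) give
\[
\sum_{b\in B}x_bf(b)\le\sum_{b\in B}f^+(b)-\delta\sum_{b\in B}|f(b)|
\le\sum_{b\in B}f^+(b)-\sum_{b\in J}|f(b)|
\le\sum_{b\notin J}f^+(b)+\sum_{b\in J'}f(b).
\]
The function $f\mapsto\sum_{b\notin J}f^+(b)$ is the support function of the compact convex set $\phi([0,1]^{B\setminus J})$. By the separation theorem, $\phi(x)-y=\phi(x')$ for some $x'\in[0,1]^{B\setminus J}$.

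\emph{Rounding.} By \eqref{eq:kernel} and (a), $|f(b)|\le|f|_I$ for all $f\in V_\R$ and $b\in B$. So evaluation at $b$ is represented by a vector $a_b\in\R^I$ of norm at most $1$; that is, $\phi(a_b)=\phi(b)$. Fact~\ref{fact:round} gives a set $T_0\subset B\setminus J$ for which
\[
u=\sum_{b\notin J}\big(x_b'-1_{T_0}(b)\big)a_b
\]
satisfies $\|u\|_\infty=O(\sqrt{\log(6m)})$. Moreover $\phi(u)=\phi(x)-y-\phi(T_0)$, which lies in $\LL$.

\emph{Absorbing the error.} By (a) and Lemma~\ref{lem:cover} there is $z\in\Z^I$ with $\phi(z)=\phi(u)$ and
\[
\|z\|_\infty\le\|u\|_\infty+2c_3L\sqrt{\log(18m)}\le K.
\]
By \eqref{eq:absorb} there is $T_1\subset J$ with $\phi(T_1)=y+\phi(z)=\phi(x)-\phi(T_0)$. The sets $T_0$ and $T_1$ are disjoint, so $T=T_0\cup T_1$ has $\phi(T)=\phi(x)$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\subsection{Proof of counting theorem}

We prove Theorem~\ref{thm:count}. By taking complements we may assume $p\le\frac12$. We may also assume $N\ge2c_3^2d^2L^4$. Let $T$ be a $p$-random set and put $N'=p(1-p)|B|\in[N/2,N]$. For $f\in V_\R$ let
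\[
F(f)=\prod_{b\in B}\big(1-p+pe^{2\pi if(b)}\big)e^{-2\pi ipf(b)},\qquad Q(f)=2\pi^2N'\|f\|^2.
\]
By divisibility, $F$ is a function on the torus $\TT=V_\R/V_\Z$. Normalize Lebesgue measure on $V_\R$ so that $\TT$ has volume $1$. As in \cite{KLP}, Fourier inversion and a Gaussian integral give
\[
\Pr[\phi(T)=p\,\phi(B)]=\int_\TT F,\qquad
\mathcal Z:=\int_{V_\R}e^{-Q}=\frac{\rho(V)}{(2\pi p(1-p))^{d/2}}.
\]
Since $1\in V$, the event on the left says that $T$ is a solution of size $N$. Each such solution has probability $p^N(1-p)^{|B|-N}$. So we must show that $\int_\TT F=\mathcal Z(1+O(d^2/N))$.

Let $\eta\le\frac18$ be a small absolute constant, chosen below independently of $C_0$, and let $\MM=\{f:\|f\|\le\eta/\sqrt d\}$. By \eqref{eq:kernel}, functions in $\MM$ are bounded by $\eta$, so $\MM$ embeds in $\TT$.

\paragraph{Away from zero.} The identity $|1-p+pe^{2\pi ix}|^2=1-4p(1-p)\sin^2(\pi x)$ gives
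\[
|F(f)|\le\exp\big(-8N'\,\Ex_b\dist(f(b),\Z)^2\big).
\]
Take $S$ from Lemma~\ref{lem:extremal} and define $\tau\ge\sigma$ by $\pi\tau^2=4N'/(dL)$. Then $\pi\tau^2|S|\le8N'$ and $\pi\tau^2|f|_S^2\ge2N'\|f\|^2$. Jensen's inequality gives $|F(f)|\le\Ex_g\prod_{b\in gS}\vartheta_\tau(f(b))$. The group $G$ preserves $\MM$ and the measure on $\TT$, so
\[
\int_{\TT\setminus\MM}|F|\le\int_{\TT\setminus\MM}\prod_{b\in S}\vartheta_\tau(f(b))\,df
\le\Theta_\tau(S)\int_{V_\R}e^{-\pi\tau^2|f|_S^2}df-\int_\MM e^{-\pi\tau^2|f|_S^2}df.
\]
In the last step we unfolded the integral over all of $\TT$, and kept only one term of the product on $\MM$. By \eqref{eq:power} the right side is at most
\[
\big(2^{-\tau^2/\sigma^2}+e^{-\eta^2N'/d}\big)\int_{V_\R}e^{-N'\|f\|^2}df
=\big(2^{-\tau^2/\sigma^2}+e^{-\eta^2N'/d}\big)(2\pi^2)^{d/2}\mathcal Z.
\]
This also bounds $\int_{V_\R\setminus\MM}e^{-Q}$. Both $\tau^2/\sigma^2$ and $\eta^2N'/d$ are at least a constant times $X=N/(c_3^2dL^3)\ge dL$. Since $d+\log N=o(X)$, the bound is at most $\mathcal Z/N$.

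\paragraph{Near zero.} On $\MM$, Taylor expansion gives $F=e^{-Q+iW+E}$, where
\[
W=\alpha\,\Ex_bf(b)^3,\qquad|E|\le R:=C_1N\,\Ex_bf(b)^4.
\]
Here $\alpha=O(N)$ is real, and $C_1$ is an absolute constant that does not depend on $\eta$. Choose $\eta$ so that $C_1\eta^2\le\frac14$. Then
\[
|\operatorname{Re}F-e^{-Q}|\le e^{-Q}\big(\tfrac12W^2+e^R-1\big).
\]
Let $f$ now be a Gaussian vector with density $e^{-Q}/\mathcal Z$. The covariance of $f(b)$ and $f(b')$ is $k_b(b')/(4\pi^2N')$. We have $\Ex_{b'}k_b(b')=1$ and $\Ex_{b'}|k_b(b')|^3\le d^2$. Wick's formula therefore gives
\[
\Ex\,W^2=\frac{\alpha^2}{(4\pi^2N')^3}\,\Ex_{b,b'}\big[9d^2k_b(b')+6k_b(b')^3\big]=O(d^2/N).
\]

For the remaining term we use the geometric Brascamp--Lieb inequality \cite{Ball}. In Gaussian form it states the following. If unit vectors $u_b$ and weights $\lambda_b>0$ satisfy $\sum_b\lambda_bu_b\otimes u_b=\mathrm{Id}$, and $\zeta$ is a standard Gaussian vector, then
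\[
\Ex\prod_b\psi(\ip{\zeta,u_b})^{\lambda_b}\le\prod_b\big(\Ex\,\psi(\ip{\zeta,u_b})\big)^{\lambda_b}
\qquad\text{for all measurable }\psi\ge0.
\]
After scaling, it applies to $f$ with $u_b=k_b/\sqrt d$ and $\lambda_b=d/|B|$. Take $\psi(x)=\exp(C_1\frac Nd\min(x^4,\eta^2x^2))$. Then $\psi\ge1$, and $e^R=\prod_b\psi(f(b))^{d/|B|}$ on $\MM$. Each $f(b)$ equals $\xi\sqrt{d/(4\pi^2N')}$ for a standard normal variable $\xi$, so
\[
\Ex\,\psi(f(b))\le1+C_1\frac dN\,\Ex\big[\xi^4e^{\xi^2/4}\big]=1+O(d/N).
\]
Hence $\Ex[(e^R-1)1_\MM]\le(1+O(d/N))^d-1=O(d^2/N)$. Since $\int_\TT F$ is real, these estimates together prove Theorem~\ref{thm:count}.\qed

\section{Summary and open problems}\label{sec:summary}

Under the hypotheses of \cite{KLP}, the worst-case threshold for existence is $c_3d$, up to a polylogarithmic factor. We have not tried to optimize that factor. Some of its powers of the logarithm should be removable, and we do not know whether any dependence on $c_2$ is needed.

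Our lower bound concerns the general theorem, and individual families may do better. For $t$-wise permutations with fixed $t\ge4$, the least possible size now lies between about $n^t$ and $n^{2t+o(1)}$. Closing this gap requires either a better lower bound or solutions with far fewer points than there are constraints.

We still assume that $V^\perp$ is spanned by short vectors, and we say nothing new about the size of $c_1$. So the conjecture of \cite{KLP} that every transitive group action has a uniform subset of polynomial size is not settled here.

Finally, our proof is not algorithmic. The sets $A$ in Claim~\ref{cl:most} can be exponentially large, and Lemma~\ref{lem:cover} asks for a nearby lattice point. It would be interesting to find solutions of size \eqref{eq:new} in polynomial time.

\begin{thebibliography}{99}
\small

\bibitem{Ball} K. Ball, Volumes of sections of cubes and related problems, in \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1376, Springer, 1989.

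\bibitem{Ban93} W. Banaszczyk, New bounds in some transference theorems in the geometry of numbers, \emph{Math. Ann.} 296 (1993).

\bibitem{Ban98} W. Banaszczyk, Balancing vectors and Gaussian measures of $n$-dimensional convex bodies, \emph{Random Structures Algorithms} 12 (1998).

\bibitem{BDM} S. Borst, D. Dadush and D. Mikulincer, Integrality gaps for random integer programs via discrepancy, arXiv:2203.11863.

\bibitem{CHMZ} L. Chen, T. Hu, Y. Mao and G. Zhang, Dense subset sum in multi-dimension, arXiv:2607.10343.

\bibitem{CGFS} F. Chung, R. Graham, P. Frankl and J. Shearer, Some intersection theorems for ordered sets and graphs, \emph{J. Combin. Theory Ser. A} 43 (1986).

\bibitem{CFP} D. Conlon, J. Fox and H. T. Pham, Homogeneous structures in subset sums and non-averaging sets, preprint, 2023.

\bibitem{FLV} A. Fazeli, S. Lovett and A. Vardy, Nontrivial $t$-designs over finite fields exist for all $t$, arXiv:1306.2088.

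\bibitem{FS} C. Franks and M. Saks, On the discrepancy of random matrices with many columns, arXiv:1807.04318.

\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo and D. Osthus, The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$, \emph{Mem. Amer. Math. Soc.} 284 (2023).

\bibitem{GLL} R. L. Graham, S.-Y. R. Li and W.-C. W. Li, On the structure of $t$-designs, \emph{SIAM J. Algebraic Discrete Methods} 1 (1980).

\bibitem{GJ} J. E. Graver and W. B. Jurkat, The module structure of integral designs, \emph{J. Combin. Theory Ser. A} 15 (1973).

\bibitem{Grayson} D. Grayson, Reduction theory using semistability, \emph{Comment. Math. Helv.} 59 (1984).

\bibitem{HS} N. Harvey and A. Sahami, Explicit orthogonal arrays and universal hashing with arbitrary parameters, arXiv:2405.08787.

\bibitem{HR} R. Hoberg and T. Rothvoss, A Fourier-analytic approach for the discrepancy of random set systems, arXiv:1806.04484.

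\bibitem{Keevash} P. Keevash, The existence of designs, arXiv:1401.3665.

\bibitem{KLP} G. Kuperberg, S. Lovett and R. Peled, Probabilistic existence of regular combinatorial structures, \emph{Geom. Funct. Anal.} 27 (2017), 919--972; arXiv:1302.4295.

\bibitem{LT} M. Ledoux and M. Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

\bibitem{LSV} L. Lov\'asz, J. Spencer and K. Vesztergombi, Discrepancy of set-systems and matrices, \emph{European J. Combin.} 7 (1986).

\bibitem{LRV} S. Lovett, S. Rao and A. Vardy, Probabilistic existence of large sets of designs, arXiv:1704.07964.

\bibitem{MR} D. Micciancio and O. Regev, Worst-case to average-case reductions based on Gaussian measures, \emph{SIAM J. Comput.} 37 (2007).

\bibitem{RS} O. Regev and N. Stephens-Davidowitz, A reverse Minkowski theorem, \emph{Ann. of Math.} 199 (2024); arXiv:1611.05979.

\bibitem{SW} K.-U. Schmidt and C. Wei{\ss}, Existence of small ordered orthogonal arrays, arXiv:2109.01586.

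\bibitem{Stuhler} U. Stuhler, Eine Bemerkung zur Reduktionstheorie quadratischer Formen, \emph{Arch. Math.} 27 (1976).

\bibitem{Sz} E. Szemer\'edi, On sets of integers containing no four elements in arithmetic progression, \emph{Acta Math. Acad. Sci. Hungar.} 20 (1969).

\bibitem{Tal} M. Talagrand, Embedding subspaces of $L_1$ into $\ell_1^N$, \emph{Proc. Amer. Math. Soc.} 108 (1990).

\bibitem{Tropp} J. A. Tropp, User-friendly tail bounds for sums of random matrices, \emph{Found. Comput. Math.} 12 (2012).

\bibitem{Weiss} C. Wei{\ss}, Nontrivial $t$-designs in polar spaces exist for all $t$, arXiv:2311.08288.

\end{thebibliography}

\end{document}
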